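\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\title[Cocycles over higher-rank triangular actions]{Cocycles over higher-rank triangular actions on quotients of semisimple Lie groups: the complete list of exceptions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem*{theoremAp}{Theorem A$'$}
\newtheorem*{theoremBp}{Theorem B$'$}
\newtheorem{result}{Theorem}
\renewcommand{\theresult}{\Alph{result}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\UE}{\mathcal{U}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\n}{\mathfrak{n}}
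\newcommand{\z}{\mathfrak{z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\Sl}{\mathfrak{sl}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\su}{\mathfrak{su}}
\newcommand{\fsp}{\mathfrak{sp}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Sp}{\mathrm{Sp}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\re}{Re}

\begin{document}

\begin{abstract}
Let $G$ be a linear semisimple Lie group without compact factors, and let $H$ be a connected unipotent, or more generally triangular, subgroup containing $\RR^2$. We prove that smooth $\RR$-valued cocycles over the action of $H$ on any irreducible quotient $G/\Gamma$ are smoothly cohomologous to constants, unless $H$ lies in one of four explicit subgroups of a factor of type $\SL(n,\RR)$, $\SO(p,q)$ or $\SU(p,q)$. For simple groups, each exception occurs on some quotient. In particular, the maximal unipotent subgroup of a simple group is cocycle rigid on all quotients exactly when the group has property (T).
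\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ be an irreducible lattice in a semisimple Lie group $G$. Call a connected subgroup $H\subset G$ \emph{rigid} on $G/\Gamma$ if every smooth $\RR$-valued cocycle over its action is cohomologous to a homomorphism through a smooth transfer function. This paper determines which unipotent subgroups of dimension at least two are always rigid.

Katok and Spatzier \cite{KS2,KS} proved rigidity for the standard higher-rank Anosov and partially hyperbolic actions, and Wang \cite{W2} treated general higher-rank partially hyperbolic abelian actions. The unipotent theory starts from the description by Flaminio and Forni \cite{FF} of the obstructions for the horocycle flow. Mieczkowski \cite{M} used it to prove rigidity for two actions of $\RR^2$ on quotients of $\SL(2,\RR)\times\SL(2,\RR)$, and he found obstructions for the unipotent subgroup of $\SL(2,\CC)$.

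Ram\'\i rez \cite{R} proved rigidity in semisimple groups for three classes of actions: those generated by a nilpotent and a commuting semisimple element, on compact quotients; those of the unipotent subgroup of an embedded product of two copies of $\SL(2,\RR)$ or its finite covers; and those of maximal unipotent subgroups containing the latter. Wang \cite{W1} settled the case of two commuting root subgroups of $\SL(n,\RR)$, with tame estimates, and found counterexamples when they share a row or a column. Further split groups and discrete actions are treated in \cite{W1,TW}, and obstructions for horospherical subgroups of $\SO(n,1)$ are announced in \cite{R2}. The positive results for unipotent planes in these papers rest on one generator commuting with a copy of $\Sl(2,\RR)$ through the other. Many planes, including all those in $\Sl(3,\RR)$ or in rank one, have no such generators.

We remove this hypothesis and find all the exceptions. Groups are connected and linear throughout. A subalgebra is \emph{triangular} if it is conjugate into the solvable part of an Iwasawa decomposition; unipotent subalgebras are the main example. We say it has \emph{higher rank} if it contains a two-dimensional abelian subalgebra.

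\begin{theoremAp}
Let $\g$ be a noncompact simple Lie algebra and $\h$ a higher-rank triangular subalgebra. The corresponding subgroup is rigid on $G/\Gamma$, for every $G$ with Lie algebra $\g$ and every lattice $\Gamma$, if and only if no isomorphism of $\g$ with a matrix algebra below carries $\h$ into the subalgebra indicated:
\begin{enumerate}
\item[(E1)] $\operatorname{span}(E_{21},\dots,E_{n1})\subset\Sl(n,\RR)$, $n\ge3$;
\item[(E2)] $\so(n-1,1)\subset\Sl(n,\RR)$, $n\ge4$;
\item[(E3)] $\so(p,1)\subset\so(p,q)$, $p\ge3$, $q\ge1$;
\item[(E4)] $\su(p,1)\subset\su(p,q)$, $p\ge2$, $q\ge1$.
\end{enumerate}
\end{theoremAp}

Here the $E_{ij}$ are the elementary matrices, the embeddings are the standard ones, and $p<q$ is allowed. A consequence is the final form of the theorem of \cite{R} on maximal unipotent subgroups.

\begin{theoremBp}
Let $\g$ be a noncompact simple Lie algebra. Maximal unipotent subgroups are rigid on $G/\Gamma$, for every $G$ with Lie algebra $\g$ and every lattice $\Gamma$, if and only if these groups $G$ have property {\rm(T)}.
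\end{theoremBp}

Section \ref{results} gives the statements for semisimple groups and arbitrary unitary representations with a spectral gap.

\section{Background, Definitions, and Statement of Results}

From now on $G$ is a connected linear semisimple Lie group without compact factors, and $\g$ is its Lie algebra. We fix an Iwasawa decomposition $G=K\exp(\fa)\exp(\n_0)$. An element $X\in\g$ is \emph{elliptic} if $\exp(\RR X)$ is relatively compact.

\subsection{Cocycles}\label{cocycles}
For a unitary representation $(\pi,\HH)$ of $G$, we write $\HH^r$ for the Sobolev spaces, $\|\cdot\|_r$ for their norms, and $V=\HH^\infty$ for the smooth vectors. A \emph{cocycle} on a subalgebra $\h$ is a linear map $\omega:\h\to V$ with
\[
X\omega(Y)-Y\omega(X)=\omega([X,Y]).
\]
It is a \emph{coboundary} if $\omega(X)=XP$ for some $P\in V$ and all $X\in\h$. The quotient space is $H^1(\h,V)$.

A \emph{smooth cocycle} over the action of a connected subgroup $H$ on $G/\Gamma$ is a smooth map $\alpha$ from $H$ to the real smooth vectors of $L^2(G/\Gamma)$ such that $\alpha(h_1h_2)(x)=\alpha(h_1)(h_2x)+\alpha(h_2)(x)$. Its mean is a homomorphism $H\to\RR$. Subtracting the mean and differentiating gives a cocycle on $\h$ for the representation $L^2_0(G/\Gamma)$ on functions of mean zero. Hence $H$ is rigid if $H^1(\h,L^2_0(G/\Gamma)^\infty)=0$. The converse holds for simply connected $H$, and so for triangular $H$. Transfer functions are always understood to be smooth vectors.

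\subsection{Some useful theorems and definitions}

\subsubsection{Decay of matrix coefficients}
We say that $\pi$ has a \emph{spectral gap} if no simple factor of $G$ has almost invariant vectors. This holds for $L^2_0(G/\Gamma)$ when $\Gamma$ is irreducible (see \cite{KM,KeS}), and for irreducible representations that are nontrivial on each simple factor \cite{C}. It implies \cite{KS2,KM} that, for some $r,\eta>0$,
\begin{equation}\label{decay}
|\langle\pi(g)f,w\rangle|\le C\|\Ad g\|^{-\eta}\|f\|_r\|w\|_r .
\end{equation}
In particular, non-elliptic elements of $\g$ have no eigenvectors in $\HH$. We need two sharper bounds.

\begin{theorem}[Oh \cite{Oh}]\label{Oh}
Let $G$ be simple of real rank at least two, and let $\pi$ have no invariant vectors. Let $\chi$ be a sum of strongly orthogonal non-multipliable restricted roots. For $X\in\fa$, let $|X|_\chi$ be the maximum of $\chi$ on the Weyl orbit of $X$. Then, for some $r$, all $\epsilon>0$ and all $k,k'\in K$,
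\[
|\langle\pi(ke^Xk')f,w\rangle|\le C_\epsilon e^{-(1/2-\epsilon)|X|_\chi}\|f\|_r\|w\|_r .
\]
\end{theorem}

The passage from $K$-finite to smooth vectors is as in \cite{KS2}. Taking $\chi$ to be the highest root gives \eqref{decay} for every $\eta<1/2$.

The next statement follows from the classification in \cite{BS}. It is usually expressed by saying that the integrability exponent of $\Sp(m,1)$ is $2m+1$; compare \cite{C,Li}.

\begin{theorem}\label{quat}
Let $m\ge2$, and let $X\in\fa\subset\fsp(m,1)$ have eigenvalues $1,0,-1$ in the defining representation. The $K$-finite coefficients of every nontrivial irreducible unitary representation of $\Sp(m,1)$ are $O(e^{-(2-\epsilon)t})$ on $Ke^{tX}K$, $t\ge0$, for every $\epsilon>0$.
\end{theorem}

\subsubsection{The horocycle flow}
A \emph{triple} $(U,D,F)$ satisfies $[D,U]=2U$, $[D,F]=-2F$ and $[U,F]=D$. It spans a subalgebra $\fs$, whose group $S\subset G$ is $\SL(2,\RR)$ or $\mathrm{PSL}(2,\RR)$.

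\begin{theorem}[Flaminio--Forni \cite{FF}]\label{FF}
Let $\tau$ be a nontrivial irreducible unitary representation of $S$, and let $f\in\tau^\infty$.
\begin{enumerate}
\item The $U$-invariant distributions form a space of dimension at most two. Each eigenvalue $\beta$ of $T\mapsto T\circ D$ on this space, called an \emph{exponent}, satisfies $0<\re\beta<2$ or $\beta\in\{2,3,\dots\}$. In the first case $\re\beta=1$ if $\tau$ is tempered. In the second case the space is a line.
\item Let $0\le t<s-1$. If the invariant distributions with $\re\beta\le2s$ vanish on $f$, then $f=UP$ with $\|P\|_t\le C\|f\|_s$. The constant is uniform for $\tau$ outside a neighborhood of the trivial representation.
\item If $f=UP$ with $P$ in the Hilbert space of $\tau$, then the invariant distributions with $\re\beta\le2$ vanish on $f$.
\end{enumerate}
\end{theorem}

For $\SL(2,\RR)$ in place of $\mathrm{PSL}(2,\RR)$, see \cite{M,W1}. The endpoint $\beta=2$ of (3) is read off from the model $L^2(\RR_+,d\xi/\xi)$ of that discrete series. There $U=\pm i\xi$, smooth vectors are $\xi\varphi(\xi)$ with $\varphi$ smooth up to $0$, and the distribution is $\varphi(0)$.

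\subsubsection{Smooth vectors}
Suppose that some vector fields and their brackets of length at most $d$ span the tangent bundle. If a function and its first $2m$ derivatives along each field are locally square integrable, then it has local Sobolev regularity $2m/d-1$ (see \cite{KS} and the account in \cite{W2}). Apply this to the matrix coefficients of a vector. Since weakly $C^{r+1}$ maps are $C^r$, we obtain the following.

\begin{theorem}[Katok--Spatzier]\label{KS}
Let $Y_1,\dots,Y_q$ generate $\g$. For every $r$ there is $m$ such that, in any continuous representation of $G$ on a Hilbert space, a vector in the domain of every $Y_i^m$ is of class $C^r$.
\end{theorem}

\subsubsection{First cohomology of semisimple algebras}
Call an irreducible finite-dimensional module \emph{special} if the algebra is $\so(m,1)$ and the module consists of the harmonic polynomials of some degree, or if the algebra is $\su(m,1)$ and the module is a symmetric power of $\CC^{m+1}$ or of its dual. The trivial module is included.

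\begin{theorem}[Raghunathan, Vogan--Zuckerman; see \cite{Ra,VZ,BW}]\label{VZ}
Let $L$ be a connected linear semisimple group without compact factors. Let $\tau$ be an irreducible unitary representation, nontrivial on each simple factor, and let $E$ be an irreducible finite-dimensional module with $H^1(\fl,\Hom(E,\tau^\infty))\ne0$. Then $\fl$ is $\so(m,1)$ or $\su(m,1)$, and $E$ is special. Only finitely many $\tau$ occur for a given $E$. For $\su(2,1)$ none of them is tempered.
\end{theorem}

The references use relative Lie algebra cohomology. In degree one it agrees with the above, because the coefficient module has no invariants.

\subsection{Main results}\label{results}
A subalgebra $\h\subset\g$ is \emph{exceptional} if it lies in a simple ideal, and some isomorphism of that ideal with a matrix algebra carries $\h$ into one of the subalgebras (E1)--(E4).

\begin{result}\label{A}
Let $\pi$ have a spectral gap. Suppose that the subalgebra $\h\subset\g$ contains one of the following:
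\begin{enumerate}
\item a higher-rank triangular subalgebra that is not exceptional;
\item an abelian plane with no nonzero elliptic element, in which some $\ad X$ has an eigenvalue with nonzero real part.
\end{enumerate}
Then $H^1(\h,V)=0$. In particular, the connected subgroup with Lie algebra $\h$ is rigid on $G/\Gamma$ for every irreducible lattice $\Gamma$.
\end{result}

\begin{result}\label{B}
Let $\g$ be simple, and let $\h$ be a nonzero exceptional triangular subalgebra. There are a group $G$ with Lie algebra $\g$ and a lattice $\Gamma$ such that the corresponding subgroup is not rigid on $G/\Gamma$.
\end{result}

\begin{corollary}
Let $G$ be simple, and either of type $G_2$, $F_4$, $E_6$, $E_7$, $E_8$, or complex of rank at least two, or locally isomorphic to one of
\begin{gather*}
\Sp(2n,\RR)\ (n\ge3),\qquad \SL(n,\mathbb H)\ (n\ge3),\\
\Sp(p,q)\ (p+q\ge3),\qquad \SO^*(2n)\ (n\ge5).
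\end{gather*}
Then every connected subgroup containing a two-dimensional unipotent subgroup is rigid on every $G/\Gamma$.
\end{corollary}

\begin{proof}
None of these Lie algebras appears in (E1)--(E4).
\end{proof}

\begin{remark}
For linear groups, Theorem \ref{A} contains the three theorems of \cite{R}, without cocompactness and without their conditions on the simple factors. Case (2) is essentially contained in \cite{KS2,W2}, and we include its short proof. The new part is case (1).
\end{remark}

\begin{remark}
The paper \cite{R} also allows nonlinear finite covers, and for these our list would be incomplete. In the oscillator representation of the metaplectic group on $L^2(\RR^n)$, $n\ge2$, the operators $ix_1^2$ and $ix_1x_2$ applied to $e^{-|x|^2}/x_1$ give a nontrivial cocycle. We do not classify the exceptions for such covers. Nor do we decide, for an exceptional subalgebra, exactly which lattices fail to be rigid.
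\end{remark}

\section{Proof of Theorem \ref{A}}

\subsection{Strategy}
Throughout this section $\pi$ has a spectral gap. The main case is a unipotent $\h$. For a central $U\in\h$, a nontrivial cocycle gives a nonzero class in $V/UV$ that is killed by $\h$. Complete $U$ to a triple $(U,D,F)$.

We first use decay of matrix coefficients to replace this class by an eigenvector of $D$. This fails only in case (E1). The eigenvector then yields a $\g$-module on which the triple and the leading terms of $\h$ act locally finitely. We study the largest subalgebra with that property, a device due to Fernando \cite{Fe} and Kac. Theorem \ref{VZ} forces it to have rank one and to be embedded in $\g$ in a very restricted way. Classifying these embeddings gives (E2)--(E4).

\subsection{Restatement of the problem}

\begin{lemma}\label{restrict}
Let $\omega$ be a cocycle on $\h$. If $\omega(X)\in XV$ for one non-elliptic $X\in\h$, then $\omega$ is a coboundary.
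\end{lemma}

\begin{proof}
After subtracting a coboundary, $\omega(X)=0$. Then $X\omega(Y)=\omega([X,Y])$, so the finite-dimensional space spanned by $\omega(\h)$ is $X$-invariant. It is zero because $X$ has no eigenvectors.
\end{proof}

We may therefore assume that $\h$ is itself the subalgebra in (1) or (2).

\begin{proof}[Proof of Theorem \ref{A} in case {\rm(2)}]
Complete $X$ to a basis $X,Y$ such that the hyperbolic part of $Y$ is zero or independent of that of $X$. Then $\|\Ad e^{tX+sY}\|\ge e^{c|t|}$ for some $c>0$. Put $f=\omega(X)$. The cocycle identity gives $\pi(e^{sY})f-f\in XV$. Hence, for $w\in V$,
\[
\int_\RR\langle\pi(e^{tX})f,w\rangle\,dt=\int_\RR\langle\pi(e^{tX+sY})f,w\rangle\,dt .
\]
The right side tends to $0$ as $s\to\infty$, by \eqref{decay} and dominated convergence. So in $\HH^{-r}$ we can define
\[
P=-\int_0^\infty\pi(e^{tX})f\,dt=\int_{-\infty}^0\pi(e^{tX})f\,dt,\qquad XP=f.
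\]
There is a basis of $\g$ consisting of vectors $Z$ for which $\Ad(e^{-tX})Z$ grows at most polynomially on one of the two half-lines. The corresponding integral shows that $Z^kP\in\HH^{-r}$ for all $k$. By Theorem \ref{KS}, $P$ is a smooth vector of $\HH^{-r}$, that is, $P\in V$. Lemma \ref{restrict} finishes the proof.
\end{proof}

\subsection{Invariant distributions and obstructions}
Fix a triple $(U,D,F)$. Let $\g_i$ be the eigenspaces of $\ad D$, and write $Y=\sum Y_i$ accordingly. Put $\n=\bigoplus_{i>0}\g_i$. The centralizer $\z$ of $U$ is graded and lies in $\g_0+\n$, and $\z\cap\g_0$ commutes with $\fs$.

Decompose $\pi|_S$ into irreducible representations $\tau$. The \emph{obstructions} of $f\in V$ are the values of the $U$-invariant distributions on the components $f_\tau$, up to null sets. We write $U\HH$ for the range of the skew-adjoint operator $U$. The space $V/UV$ is a module over $\RR D+\z$, with quotient seminorms $\|\cdot\|_r$. Part (2) below uses the centralizer in the manner of \cite{R,W1}.

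\begin{lemma}\label{basic}
Let $f\in V$ have class $v\in V/UV$.
\begin{enumerate}
\item $f\in U\HH$ if and only if its obstructions with $\re\beta\le2$ vanish. The space $V\cap U\HH$ is closed in $V$ and stable under $\RR D+\z$.
\item $f\in UV$ if and only if all its obstructions vanish. The space $UV$ is closed.
\item Let $f\in U\HH$ and $p_N(x)=\prod_{n=2}^N(x-n)$. For each $r$ there is $N$ such that $\|q(D)p_N(D)v\|_r=0$ for all polynomials $q$.
\item Let $Y$ be non-elliptic and commute with $\fs$. If $Yf\in UV$, then $f\in UV$. If $Yf\in U\HH$, then $f\in U\HH$.
\end{enumerate}
\end{lemma}

\begin{proof}
Solutions of $UP=f$ in $\HH$ are unique. Theorem \ref{FF} with $s=5/4$ and $t=0$ gives the criterion in (1), together with the bound $\|P\|\le C\|f\|_2$. So $V\cap U\HH$ is closed. It is invariant under $\exp(\RR D)$ and $\exp\z$, which proves (1). The bound also lets us differentiate the equation along $\z$. Hence $P$ is in the domain of $Y^m$ for all $Y\in\z$ and all $m$.

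The element $F$ and the subalgebra $\z$ generate $\g$. By Theorems \ref{FF} and \ref{KS}, for every $r$ there is thus $N$ such that $P\in\HH^{r+1}$ whenever the obstructions with $\re\beta\le N$ vanish. This proves the criterion in (2), and closedness follows from the estimates of Theorem \ref{FF}.

In (3), these obstructions vanish for $q(D)p_N(D)f$. Approximating its solution in $\HH^{r+1}$ by smooth vectors proves the claim.

For (4), let $f_\epsilon$ be the spectral projection of $f$ to $\{|Y|>\epsilon\}$. It is the image of $Yf$ under a bounded operator commuting with $S$. So $UP=f_\epsilon$ has an $S$-smooth solution in the first case, and a solution in $\HH$ in the second. As $Y$ has no kernel, $f_\epsilon\to f$ in every Sobolev norm of $S$. The estimates of Theorem \ref{FF} let us pass to the limit, and (2) completes the first case.
\end{proof}

By (2), the condition $f\in UV$ can be tested after restricting $\pi$ to any subgroup containing $S$, and then in almost every constituent of a direct integral decomposition. We call this \emph{testing on constituents}. Also by (2), every eigenvalue of $D$ on $V/UV$ is an exponent.

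Say that $v$ has \emph{finite type} if $p(D)f\in U\HH$ for some polynomial $p\ne0$. The \emph{leading term} of a nonzero $W\in\z$ is its nonzero component $W_j$ with the least $j$.

\begin{lemma}\label{leading}
If $v\ne0$ has finite type, then $D$ has an eigenvector $v'\in V/UV$ that is killed by the leading term of every $W\in\z$ with $Wv=0$.
\end{lemma}

\begin{proof}
Let $N_r$ be the space of classes $w$ with $\|q(D)w\|_r=0$ for all polynomials $q$. These closed subspaces decrease to $0$, and $\z N_{r+1}\subset N_r$. By Lemma \ref{basic}(3), the image of $v$ modulo $N_r$ is killed by some $p(D)p_N(D)$, so it is a finite sum of generalized eigenvectors.

For fixed $\beta$, the components with eigenvalue $\beta$ are compatible as $r$ varies. Since $V/UV$ is complete, they define a class $v_\beta$ with $(D-\beta)^{1+\deg p}v_\beta=0$. Only roots of $p$ and integers $\beta\ge2$ occur. Choose $v_\beta\ne0$ with $\re\beta$ least.

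If $W$ has leading term $W_j$, then modulo each $N_r$ the component of $Wv$ with eigenvalue $\beta+j$ is $W_jv_\beta$. So $Wv=0$ implies $W_jv_\beta=0$. Any eigenvector in $\CC[D]v_\beta$ will do.
\end{proof}

\subsection{Obstructions of a cocycle have finite type}
Grade the enveloping algebra $\UE(\g)$ by $\ad D$, and set
\[
V_k=\sum_{m\ge k}\UE(\g)_mV=\sum_{m\ge k}\UE(\n)_mV .
\]
The two sums agree by the Poincar\'e--Birkhoff--Witt theorem. The space $V_k$ is stable under $\g_0+\n$ and its group, and $\g_iV_k\subset V_{k+i}$.

\begin{lemma}\label{deep}
If $\pi$ is irreducible, then for each $k$ there is a polynomial $p\neq0$ with $p(D)V\subset V_k$. If $k$ is large, $f\in V_k$ and $w\in V$, then
\[
|\langle\pi(e^Y)f,w\rangle|\le C(1+|Y|)^{-4}
\]
for $Y$ in each of the following subspaces:
\begin{enumerate}
\item $\RR U$;
\item $\g_2$, if $G$ is simple and $D$ is the coroot of the highest restricted root;
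\item a plane in $\n$ that projects injectively to each simple factor, if all factors have real rank one.
\end{enumerate}
\end{lemma}

\begin{proof}
The first assertion is the argument of Casselman and Osborne \cite{CO}. The center of $\UE(\g)$ acts on $V$ by scalars. On $V/\n V$ it acts through the Harish-Chandra homomorphism into the center of $\UE(\g_0)$, which is integral over the image. So $D$ satisfies a polynomial equation on $V/\n V$. The same then holds on $V_m/V_{m+1}$, a quotient of $\UE(\n)_m\otimes V/\n V$.

For the estimate, we claim that for large $Y$
\[
e^Y=h\,b\,e^Z,\qquad h\text{ bounded},\qquad |Z|+\|\Ad b|_{\n}\|\le C|Y|^{-1/2}.
\]
In a group of real rank one, write a large unipotent element as $axa^{-1}$. Here $a$ is an expanding diagonal element, and $x$ lies in a compact set of unipotent elements different from the identity. The Bruhat decomposition gives $x=\bar n_1\sigma\bar n_2$ with bounded factors, where the $\bar n_i$ lie in the opposite unipotent group and $\sigma$ inverts $a$. Thus
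\[
axa^{-1}=(a\bar n_1a^{-1}\sigma)\,a^{-2}\,(a\bar n_2a^{-1}).
\]
This proves the claim when applied in $S$, in the subgroup generated by $\g_{\pm2}$, or in each simple factor, respectively.

By Taylor's formula, $\pi(e^Z)f=\sum_{i<8}Z^if/i!+O(|Z|^8)$ in $\HH$. For large $k$, the sum is a bounded combination of finitely many fixed vectors $X_1\cdots X_8f'$ with $X_i\in\n$ and $f'\in V$. Moving each $X_i$ across $\pi(hb)$ and onto $w$ gains a factor $C|Y|^{-1/2}$.
\end{proof}

\begin{proposition}\label{finitetype}
Let $\pi$ be irreducible and let $W\in\z\setminus\RR U$ be nilpotent. Assume that one of the following holds:
\begin{enumerate}
\item $W_0\ne0$;
\item the plane $\RR U+\RR W$ projects injectively to every simple factor, and is not a plane of matrices of rank at most one in $\g=\Sl(n,\RR)$.
\end{enumerate}
Then every $v\in V/UV$ with $Wv=0$ has finite type.
\end{proposition}

\begin{proof}
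Fix $k$ as in Lemma \ref{deep}, and consider on $V_k$ the form
\[
N(f,f')=\int_\RR\langle\pi(e^{tU})f,f'\rangle\,dt .
\]
The spectral measure of $f\in V_k$ for $U$ has a nonnegative $C^2$ density, whose value at $0$ is $N(f,f)/2\pi$. If this value is zero, the density vanishes to second order. So $N$ is positive semidefinite, with null space $V_k\cap U\HH$. The elements of $\z$ are skew-symmetric for $N$.

Let $T$ be the space of $f\in V_k$ with $W^mf\in U\HH$ for some $m$. Since $\ad W$ is nilpotent, $T$ is stable under $\RR D+\z$. On the inner product space $T/(V_k\cap U\HH)$, the operator $W$ is skew-symmetric and locally nilpotent, hence zero. The kernel $\mathfrak i$ of the action of $\RR D+\z$ on this space is an ideal. It contains $U$ and $W$, and therefore every $W_i$.

For large $k'$ we have $V_{k'}\subset\n V_k$. By Lemma \ref{deep}, some class $p(D)v$ with $p\ne0$ is thus represented by a vector $f\in\n V_k$, and $f\in T$. We must show that $N(f,f)=0$. For $Y\in\mathfrak i$, Lemma \ref{basic}(1) gives $\pi(e^{sY})f-f\in V_k\cap U\HH$. Hence
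\begin{equation}\label{trick}
N(f,f)=\int_\RR\langle\pi(e^{tU+sY})f,f\rangle\,dt\qquad(Y\in\mathfrak i,\ s\in\RR).
\end{equation}

\emph{Case 1: $W_0\ne0$.} The element $W_0$ is nilpotent, being a limit of conjugates of $W$. Since $W_0f\in U\HH$, Lemma \ref{basic}(4) applies. From now on $W\in\n$ and (2) holds.

\emph{Case 2: all factors have real rank one.} Take $Y=W$ in \eqref{trick}, let $s\to\infty$, and use Lemma \ref{deep}(3).

\emph{Case 3: some factor $G_1$ has real rank at least two, and either $G\ne G_1$ or $|D|_\chi>2$ for some $\chi$.} Let $\rho$ be a nontrivial finite-dimensional representation of the adjoint group of $G_1$, and let $d$ be the largest eigenvalue of $\rho(D)$. Then $\rho(e^{tU+sW})$ is a polynomial of degree $d$ in $t$. Its leading coefficient is a nowhere vanishing polynomial in $s$, so its norm is bounded below. Hence the set of $t$ with $\|\rho(e^{tU+sW})\|\le R$ has measure $O(R^{1/d})$, uniformly in $s$. For fixed $R$ this set is empty when $s$ is large. It follows that
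\begin{equation}\label{sublevel}
\lim_{s\to\infty}\int_\RR\|\rho(e^{tU+sW})\|^{-\gamma}\,dt=0\qquad\text{if }\gamma d>1 .
\end{equation}

If $G=G_1$, take $\rho$ with extreme restricted weight $2\chi$, as provided by the Cartan--Helgason theorem. Then $d=2|D|_\chi>4$, and Theorem \ref{Oh} bounds the integrand of \eqref{trick} by $C\|\rho\|^{-1/4+\epsilon}$. So $N(f,f)=0$.

If $G\ne G_1$, then $\pi$ is a tensor product and the bounds \eqref{decay} for its factors multiply. With $\rho$ the adjoint representation of $G_1$, the integrand is at most
\[
C\|\rho(e^{tU+sW})\|^{-1/2+\epsilon}(1+|t|+|s|)^{-\delta},
\]
where $\delta>0$ is independent of $\epsilon$. As $d\ge2$, H\"older's inequality and \eqref{sublevel} give $N(f,f)=0$.

\emph{Case 4: $G$ is simple of real rank at least two, and $|D|_\chi\le2$ for all $\chi$.} Take $D\in\fa$ dominant, and let $\theta$ be the highest restricted root. Then $\theta(D)=2$. Roots orthogonal to $\theta$ are strongly orthogonal to it, so they vanish on $D$. They span $\theta^\perp$ except in type $A$, where we also use that $D$ is conjugate to $-D$. In all types we get $D=\theta^\vee$. Thus $\n=\g_1+\g_2\subset\z$.

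If $\mathfrak i\cap\g_2\ne\RR U$, use \eqref{trick} and Lemma \ref{deep}(2). Otherwise $W_1\ne0$. Every nonzero $F'\in\g_{-2}$ belongs to a triple with middle element $D$, so $[F',W_1]\ne0$. By duality under the Killing form, $[\g_1,W_1]=\g_2$. Hence $\g_2\subset\mathfrak i$, so that $\g_2=\RR U$ and $\RR D+\z=\g_0+\n$.

The $\g_0$-module $\g_1$ is irreducible unless the restricted root system has type $A$, because otherwise $\g_0+\n$ is a maximal parabolic subalgebra. In type $A$, the equality $\dim\g_2=1$ forces $\g=\Sl(n,\RR)$. Then the nonzero proper submodules of $\g_1$ lie in the row and in the column of $U$, and by (2) neither contains $W_1$. So $\n\subset\mathfrak i$ in every case. Write $f=\sum X_if_i$ with $X_i\in\n$ and $f_i\in V_k$. Then $N(f,f)=-\sum N(f_i,X_if)=0$.
\end{proof}

\subsection{Obtaining a locally finite module}
Since $\ad U$ is nilpotent, we can localize $\UE(\g)$ at the powers of $U$. As $U$ is injective on $V$, this gives $\g$-modules
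\[
V\subset V[U^{-1}],\qquad Q=V[U^{-1}]/V .
\]
The element $U$ acts locally nilpotently on $Q$. The map $f\mapsto U^{-1}f$ identifies $V/UV$ with the kernel $Q^U$ of $U$. It commutes with $\z$ and lowers the eigenvalues of $D$ by $2$. So each eigenvalue $\lambda$ of $D$ on $Q^U$ satisfies
\begin{equation}\label{weights}
-2<\re\lambda<0\qquad\text{or}\qquad\lambda\in\{0,1,2,\dots\}.
\end{equation}
An eigenvector $P$ of the second kind generates a finite-dimensional $\fs$-module. Indeed, $F^{\lambda+1}P$ lies in $Q^U$ and has weight $-\lambda-2$, so it is zero.

We use the following standard fact twice. Symbols are regarded as polynomials on the Lie algebra by means of the Killing form $B$.

\begin{lemma}\label{symbol}
Let $M$ be a module over a complex simple Lie algebra $\ft$ that is not locally finite. If $u\in\UE(\ft)$ kills $M$, then its symbol vanishes on the orbit $\mathcal O$ of long root vectors.
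\end{lemma}

\begin{proof}
The annihilator of $M$ has infinite codimension. So the common zeros of its symbols form a nonzero closed invariant cone. Such a cone contains $\mathcal O$, whose projectivization is the only closed orbit in $\mathbb P(\ft)$.
\end{proof}

\begin{proposition}\label{integral}
Suppose that $\pi$ is irreducible, that $U$ projects nontrivially to each simple ideal of $\g$, and that none of these is $\Sl(2,\RR)$. Let $P\in Q^U$ be an eigenvector of $D$. Then $M=\UE(\g)P$ has a nonzero submodule on which $\fs$ acts locally finitely.
\end{proposition}

\begin{proof}
Suppose not. The operator $D$ is diagonalizable on $M$, and its weights differ by integers. By \eqref{weights} and the remark after it, $M^U$ has at most two weights, both in the strip $-2<\re\lambda<0$. These properties pass to submodules.

\emph{Step 1: we may assume that only one simple ideal $\ft$ of $\g_\CC$ acts nontrivially.} Let $\g_\CC=\g'\oplus\g''$ be a sum of nonzero ideals, and split the triple accordingly. The elements $U'$ and $U''$ preserve $M^U$ and raise weights by $2$, so they kill $M^U$. Let $P\in M^U$ have weight $\lambda$. The vector $(F'D''-F''D')P$ is killed by $U$ and has weight $\lambda-2$. Hence
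\[
(F'D''-F''D')P=0,\qquad D'D''P=0,
\]
where the second identity follows by applying $U'$. So $P$ is a sum of vectors on which $(D',D'')$ acts by $(0,\lambda)$ and by $(\lambda,0)$.

By symmetry, assume that a nonzero vector of the first kind occurs. By the first identity it is killed by $F'$, and hence by the span $\fs'$ of the primed triple. It generates a submodule $M'$ that is locally finite for $\fs'$. If $\fs'$ acted nontrivially on $M'$, there would be a vector of positive integral $D'$-weight killed by $U'$ and $U''$. We have just seen that there is none. So $\fs'$ acts trivially on $M'$, and so does the ideal $\g'$ that it generates. Replace $M$ by $M'$ and repeat.

\emph{Step 2: $\ft$ is symplectic, and the component of $U$ in $\ft$ is a long root vector.} In this step $U,D,F$ denote the components in $\ft$. As an $\fs$-module, $M$ is a union of modules in the Bernstein--Gelfand--Gelfand category, and only the blocks of the weights of $M^U$ occur. On each block the Casimir element $\Omega=D^2+2D+4FU$ satisfies a quadratic equation. So a nonzero polynomial in $\Omega$ kills $M$, and Lemma \ref{symbol} gives
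\[
B(x,D)^2+4B(x,U)B(x,F)=0\qquad(x\in\mathcal O).
\]
Thus $\mathcal O\cap U^\perp$ is orthogonal to $D$. It is invariant under the centralizer of $U$, so it is orthogonal to every vector of positive weight that commutes with $U$. In particular, it is orthogonal to the top eigenspace $\ft_h$ of $\ad D$.

Consequently the nonempty projective variety $\mathbb P(\mathcal O\cap\ft_{-h})$ misses $U^\perp$. This forces $h=2$, and it forces the variety to be finite. As $\ft_{-2}$ is an irreducible $\ft_0$-module, it is a line. Hence $U$ is a long root vector. Moreover $\ft_1$ commutes with $U$, so $\ft_{-1}$ contains no long root vector. This happens only for $\ft=\fsp(2n,\CC)$, $n\ge1$.

\emph{Step 3: the contradiction.} The real ideal corresponding to $\ft$ is now $\fsp(2n,\RR)$ or $\fsp(2n,\CC)$. Let $P\in M^U$ be nonzero of weight $\lambda$.

If $n\ge2$, then $\pi|_S$ is tempered by Theorem \ref{Oh} and \cite{CHH}. So $\re\lambda=-1$, and $\lambda$ is the only weight of $M^U$. This gives $\ft_1P=0$. Then $\ft_{-1}P\subset M^U$, so also $\ft_{-1}P=0$. These two spaces generate $\ft$, which contradicts $\lambda\ne0$.

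If $n=1$, the real ideal is $\Sl(2,\CC)$. The Casimir elements of $\ft$ and of $\bar\ft$ act on $V$, and hence on $Q$, by complex conjugate scalars. On $P$ these scalars are $\lambda(\lambda+2)\ne0$ and $0$, a contradiction.
\end{proof}

\subsection{Identifying the locally finite subalgebra}
An embedding of $\so(m,1)$ or $\su(m,1)$ in $\Sl(n,\RR)$, $\so(p,q)$ or $\su(p,q)$ is a \emph{block} if the defining representation restricts to the defining representation plus a trivial one.

\begin{proposition}\label{classify}
Suppose that $U$ projects nontrivially to each simple ideal of $\g$. Let $\mathcal W\subset\z$ be a set of homogeneous nilpotent elements, not contained in $\RR U$. Suppose that $F$ and all elements of $\mathcal W$ act locally nilpotently on a nonzero submodule of $Q$. Then $\g$ is isomorphic to $\Sl(n,\RR)$, $\so(p,q)$ or $\su(p,q)$, in such a way that $\fs$ and $\mathcal W$ lie in a block $\so(m,1)$, $m\ge3$, or $\su(m,1)$, $m\ge2$.
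\end{proposition}

\begin{proof}
Let $M$ be a nonzero submodule of the given one. Let $\fk$ be the complex span of the nilpotent elements of $\g_\CC$ that act locally nilpotently on $M$. Let $\fl$ be the real span of those that lie in $\g$. Each of the two sets is stable under conjugation by exponentials of its own elements, so $\fk$ and $\fl$ are subalgebras. They act locally finitely, by the Poincar\'e--Birkhoff--Witt theorem. Also $\fl$ contains $\fs$ and $\mathcal W$.

Choose $M$ with $\dim\fk$ maximal. The vectors killed by a power of a given nilpotent element form a submodule. Hence
\begin{equation}\label{maximal}
\text{a nilpotent }Y\in\g_\CC\text{ that kills a nonzero vector of }M\text{ lies in }\fk.
\end{equation}

\emph{Step 1: $\fl$ is semisimple.} On an irreducible subquotient of $\g_\CC$ or of $M$, the radical of $\fl$ acts by scalars. These are zero, because $\fl$ is spanned by elements of trace zero. So the radical acts nilpotently on $\g$ and locally nilpotently on $M$.

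Suppose the radical is nonzero. It then contains a nonzero abelian subalgebra $\fr$ that is an irreducible $\fs$-module, and $M$ contains an irreducible $\fs$-module $E$ killed by $\fr$. By Lemma \ref{basic}(4), $\fs$ acts nontrivially on $\fr$. Let $V_E\subset V[U^{-1}]$ be the preimage of $E$. This extension of $E$ by $V$ integrates to a smooth representation of the simply connected group $R$ with Lie algebra $\fs\ltimes\fr$.

Write $\HH$ as a direct integral over $\fr^*$, and let $\widehat\HH$ be the space of all measurable sections. The group $R$ acts on $\widehat\HH$, and each nonzero $Y\in\fr$ acts invertibly, by multiplication. Define
\[
\iota:V_E\to\widehat\HH,\qquad \iota(x)=Y^{-1}(Yx),
\]
which makes sense because $Yx\in V$. As $\fr$ is abelian, $\iota$ does not depend on $Y$. Hence it is $R$-equivariant. It is the identity on $V$.

Let $x=U^{-1}f$ lift a highest weight vector of $E$. We claim that $\iota(x)\in\HH$. If $E$ is nontrivial, the class of $f$ has weight at least $3$, so $f=UP$ with $P\in\HH$ by Lemma \ref{basic}(1). Take $Y\in\fr$ commuting with $U$. The relation $U(Yx)=Yf$ and the joint spectral theorem give $\iota(x)=P$. If $E$ is trivial, then $g\mapsto gx-x$ is a cocycle of $R$ in $\HH$. The pair $(R,\exp\fr)$ has relative property (T), since no probability measure on $\mathbb P(\fr^*)$ is $S$-invariant \cite{Sh}. So on $\exp\fr$ this cocycle is the coboundary of some $P\in\HH$, and again $\iota(x)=P$.

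Since $E$ is irreducible, $\iota$ now maps all of $V_E$ continuously into $\HH$. So $\iota(x)$ is an $S$-smooth solution of $UP=f$. By Lemma \ref{basic}(2), $f\in UV$, and so $x\in V$. This is a contradiction.

\emph{Step 2: $\fl$ has real rank one.} Being spanned by nilpotent elements, $\fl$ has no compact factor. Let $\fl'\subset\fl$ be any semisimple subalgebra without compact factors that contains $\fs$. Let $E\subset M$ be an irreducible $\fl'$-module. A linear lift of $E$ to $V[U^{-1}]$ defines a cocycle $c:\fl'\to\Hom(E,V)$. For a nonzero $e\in E^U$, the vector $f=c(U)e$ is not in $UV$.

Decompose $\pi$ under the group of $\fl'$. In any constituent $\tau$ where $c$ is a coboundary, $f_\tau\in U\tau^\infty$. Testing on constituents, we obtain
\begin{equation}\label{nonzero}
H^1(\fl',\Hom(E,\tau^\infty))\ne0\quad\text{for a set of $\tau$ of positive measure.}
\end{equation}
By Theorem \ref{VZ}, $\fl$ is $\so(m,1)$ with $m\ge3$ or $\su(m,1)$ with $m\ge2$, and all irreducible $\fl$-submodules of $M$ are special.

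Take $W\in\mathcal W\setminus\RR U$. Then $U$ and $W$ are independent commuting restricted root vectors of $\fl$. If they lie in the same root space, they lie with $\fs$ in a block $\so(3,1)$ of $\fl$. If not, they lie with $\fs$ in a block $\su(2,1)$. Call this block $\fl_0$.

\emph{Step 3: all constituents of $\g_\CC/\fl_\CC$ are special.} A real vector of nonzero $D$-weight in $\fk$ acts locally nilpotently, because it shifts weights in finite-dimensional $\fk$-modules. So it lies in $\fl$. Hence
\begin{equation}\label{real}
\text{an $\fl$-submodule of $\fk\cap\g$ without invariants lies in }\fl.
\end{equation}
Let $Y$ be a highest weight vector of a nonspecial constituent of $\g_\CC$, and let $P$ be a highest weight vector for $\fl_\CC$ in $M$. The sum of their weights is not special, so $YP=0$. By \eqref{maximal}, $Y\in\fk$. The sum of all nonspecial constituents is defined over $\RR$, so by \eqref{real} it lies in $\fl_\CC$.

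If $\fl=\g$ we are done, so assume $\fl\ne\g$. Then $M$ is not locally finite for $\g$. The constituents of $\fl_\CC$ are not special, so each occurs once in $\g_\CC$. Every simple ideal of $\g_\CC$ contains one of them, by the hypothesis on $U$. Two such ideals could therefore occur only for $\fl=\so(3,1)$, with one factor of $\fl_\CC$ in each. Neither would then have a nontrivial special constituent, so $\fl$ would be an ideal and $\fl=\g$. Thus $\g_\CC$ is simple.

\emph{Step 4: the case $\fl=\su(m,1)$.} Write $\g_\CC=\fl_\CC\oplus\mathfrak c\oplus\fv\oplus\bar\fv$. Here $\mathfrak c$ is the centralizer of $\fl$, and $\fv$ and $\bar\fv$ collect the nontrivial symmetric powers of the two dual defining modules.

The algebra $\fl$ acts nontrivially on $M$, since $\g$ is simple. We may label the summands so that $M$ has a constituent from the family of $\bar\fv$. The argument of Step 3 then gives $\fv\subset\fk$, and \eqref{real} gives $\fk\cap\bar\fv=0$. The space $[\fv,\fv]$ lies in $\fk$ and is orthogonal to $\fl_\CC+\mathfrak c$. Hence $\fv$ is a subalgebra.

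The Killing form vanishes on $\fv$, so $\fv$ is solvable. As $\fv=[\fl,\fv]$, it consists of nilpotent elements. Its orthogonal complement $\fl_\CC+\mathfrak c+\fv$ therefore contains a Borel subalgebra. So this complement is parabolic, and $\fl_\CC$ is an ideal of its Levi factor.

If the roots of $\fl_\CC$ are long in $\g_\CC$, only first powers occur in $\fv$, and $\fv$ is abelian. Among parabolic subalgebras with abelian nilradical, only those of $\Sl(N,\CC)$ have a Levi ideal $\Sl(m+1,\CC)$, $m\ge2$, acting on the nilradical by copies of a defining module. The restriction of $\CC^N$ to $\fl$ is not self-conjugate, so $\g=\su(p,q)$ and $\fl$ is a block.

If the roots are short, $\g_\CC$ has type $C$ or $F_4$. In $F_4$ the short $A_2$ commutes with a long $A_2$, which is impossible within a proper Levi factor. In type $C$, the defining module of $\g_\CC$ restricts to $\CC^{m+1}$, its dual, and a trivial module. We exclude this in Step 6.

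\emph{Step 5: the case $\fl=\so(m,1)$.} Now $\fl_{0,\CC}=\fs_1\oplus\fs_2$ is a sum of two copies of $\Sl(2,\CC)$, with middle elements $D_1,D_2$. Label its irreducible modules by their highest weights $(a,b)$. Special $\fl$-modules and $\fl_\CC/\fl_{0,\CC}$ restrict to sums of modules $(a,a)$. So $M$ and $\g_\CC/\fl_{0,\CC}$ contain only such modules. Let $(d,d)$ be the largest one in $\g_\CC$. Then $d\ge1$, as $\fl_0$ is not an ideal.

If $d=1$, then $\fs_1$ and $\fs_2$ belong to long roots, and $\fs_2$ is an ideal in the centralizer of $\fs_1$. The extended Dynkin diagrams show that $\g_\CC=\so(N,\CC)$, $N\ge5$, with $\CC^N$ equal to $(1,1)$ plus a trivial module. For $N=8$ this holds for exactly one of the three $8$-dimensional modules.

Let $d\ge2$. The weights of $(D_1,D_2)$ on $\g_\CC$ lie in the square $[-d,d]^2$. The corners $(d,d)$ and $(d,-d)$ are extreme points, so they are the weights of long roots $\alpha$ and $\beta$. These are orthogonal, because $\alpha\pm\beta$ are not roots. This excludes $G_2$.

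Suppose $\g_\CC$ has type $F_4$ or $E_n$. The difference of the Casimir elements of $\fs_1$ and $\fs_2$ kills $M$. By Lemma \ref{symbol}, its symbol $\Phi$ vanishes on $\mathcal O$. It is a quadratic form of rank $6$. All orthogonal pairs of long roots are conjugate in these types, so $\alpha,\beta$ are the roots $\varepsilon_1\pm\varepsilon_2$ of a subalgebra $\so(9,\CC)$. Their root vectors thus lie in a $7$-dimensional subspace in which $\mathcal O\cup\{0\}$ contains a nondegenerate quadric cone. Having rank less than $7$, $\Phi$ vanishes on every conjugate of this subspace. Conjugating by the commuting $\SL_2$ subgroups of $\alpha$ and $\beta$, we see that the coroots $\alpha^\vee,\beta^\vee$ are $\Phi$-orthogonal. This says that
\[
0=\alpha(D_1)\beta(D_1)-\alpha(D_2)\beta(D_2)=2d^2,
\]
which is false.

So $\g_\CC$ is classical. Decompose its defining module under $\fl_0$. The algebra $\g_\CC$ contains the tensor product of any two summands. Up to trivial modules, it also contains the exterior square of each summand in the orthogonal and linear cases, and the symmetric square in the symplectic and linear cases. The only modules $(a,b)$ with $a\ne b$ in $\g_\CC$ are $(2,0)$ and $(0,2)$, once each.

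By the Clebsch--Gordan rule, $\Lambda^2(a,b)$ contains $(2a,2b-2)$ and $(2a-2,2b)$, and $S^2(a,b)$ contains $(2a,2b)$ and $(2a,2b-4)$, whenever the entries are nonnegative. So the possible summands are $(0,0)$, $(1,1)$, $(1,0)$, $(0,1)$, and, in the orthogonal case, $(2,0)$ and $(0,2)$. If $(1,1)$ is absent, then $d\ge2$ forces the defining module to be $(2,0)\oplus(0,2)$. In that case $\g_\CC=\so(6,\CC)=\Sl(4,\CC)$, and $\CC^4=(1,1)$. So we may assume that $(1,1)$ is present. Then every other nontrivial summand is also $(1,1)$. Counting copies of $(2,0)$ shows that its multiplicity is one in the linear and orthogonal cases, and two in the symplectic case.

Suppose the multiplicity is one, as it also is for $d=1$. Since $(1,1)$ is of real type, the defining module has no invariant quaternionic structure. So $\g$ is $\Sl(n,\RR)$, $\so(p,q)$ or $\su(p,q)$, and $\fl_0$ is a block. In the defining module, $D$ has eigenvalues $2,0,-2$, with the first one simple. The only irreducible $\so(m,1)$-module, $m\ge4$, with this property is the defining one. Hence $\fl$ is a block too.

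\emph{Step 6: $\g$ is not symplectic.} In the cases left over from Steps 4 and 5, either $\g=\fsp(2N,\RR)$, or $\g=\fsp(p,q)$ and $\fl_0$ lies in a standard subalgebra $\fsp(3,1)$ or $\fsp(2,1)$. Let $X\in\fl_0$ have eigenvalues $1,0,-1$ in the defining representation of $\fl_0$.

In the first case $X$ has the eigenvalue $1$ twice on $\RR^{2N}$. Theorem \ref{Oh} with $\chi=2\varepsilon_1+2\varepsilon_2$ gives the decay $e^{-(2-\epsilon)t}$ along $e^{tX}$. In the second case, Theorem \ref{quat} gives the same decay in almost every constituent of the restriction of $\pi$ to the quaternionic rank one subgroup.

The radial density of Haar measure grows like $e^{2t}$ for $\so(3,1)$ and like $e^{4t}$ for $\su(2,1)$. So for $\fl_0=\so(3,1)$ these coefficients are square integrable. The spectral measure is then absolutely continuous with respect to the Plancherel measure, which has no atoms. For $\fl_0=\su(2,1)$ the coefficients lie in $L^{2+\epsilon}$, and almost every constituent is tempered \cite{CHH}. By Theorem \ref{VZ}, both conclusions contradict \eqref{nonzero} for $\fl'=\fl_0$.
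\end{proof}

\subsection{Vanishing of obstructions; proof of Theorem \ref{A}}

\begin{proof}[Proof of Theorem \ref{A} in case {\rm(1)}]
Let $\h\subset\fa+\n_0$ have higher rank, and let $\omega$ be a cocycle on $\h$ that is not a coboundary. We show that $\h$ is exceptional.

\emph{The unipotent case.} Suppose $\h\subset\n_0$. Choose a central element $U\ne0$ of $\h$. If the projection of $\h$ to some simple ideal is neither zero nor injective, choose $U$ in its kernel; this is possible because a nonzero ideal of $\h$ meets the center. Complete $U$ to a triple, and let $v$ be the class of $\omega(U)$ in $V/UV$. Then $v\ne0$ by Lemma \ref{restrict}, and $\h v=0$ by the cocycle identity. Testing on constituents, we may discard the factors to which $\h$ projects trivially, and assume that $\pi$ is irreducible.

If some projection is not injective, then $W_0\ne0$ for some $W\in\h$. By Proposition \ref{finitetype} and Lemma \ref{leading}, $W_0$ kills a nonzero class. This contradicts Lemma \ref{basic}(4). So all projections are injective, and in particular no simple ideal is $\Sl(2,\RR)$.

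Suppose $\g=\Sl(n,\RR)$ and all elements of $\h$ have rank at most one. Then its nonzero elements have a common kernel or a common image. This is case (E1), up to conjugation and $X\mapsto-X^t$.

Otherwise Proposition \ref{finitetype} applies to some $W\in\h$. Lemma \ref{leading} gives an eigenvector $P\in Q^U$ killed by the set $\mathcal W$ of leading terms of elements of $\h$. The span $\h'$ of $\mathcal W$ has the same dimension as $\h$, and the elements of $\mathcal W$ act locally nilpotently on $\UE(\g)P$. By Propositions \ref{integral} and \ref{classify}, $\fs$ and $\h'$ lie in a block.

In the defining representation, $D$ now has eigenvalues $c,0,\dots,0,-c$ with $c\in\{1,2\}$. So $\n=\g_c\oplus\g_{2c}$. Either $\g_{2c}=0$, or $\n$ is a Heisenberg algebra with one-dimensional center $\g_{2c}$. We have $\h\subset\n$, since no leading term has weight $0$. If $\g_{2c}\subset\h$, then $\h=\h'$. If not, $\h$ is the graph of a linear map from $\h'\subset\g_c$ to $\g_{2c}$. This map is $\ad Y$ for some $Y\in\g_c$, so $\h=\Ad(e^Y)\h'$. Thus $\h$ lies in a block. Every block is contained in one of (E2)--(E4), after exchanging $p$ and $q$ if necessary.

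\emph{The general case.} Suppose $\fu=\h\cap\n_0\ne\h$. A Cartan subalgebra of $\h$ maps onto $\h/\fu$, so it contains an element $X$ that is not nilpotent. If its dimension were at least two, $X$ would lie in an abelian plane, and case (2) would make $\omega$ a coboundary. So $\h=\RR X\oplus\fu$, with $\ad X$ invertible on $\fu$. Since $\h$ has higher rank, $\dim\fu\ge2$.

After scaling $X$, choose $U\ne0$ central in $\fu$ with $[X,U]=2U$. The class $v\ne0$ of $f=\omega(U)$ satisfies $\fu v=0$ and $Xv=2v$. By the Levi decomposition of the normalizer of $\RR U$, we can choose the triple so that
\[
X=D+Y+Z .
\]
Here $Y$ is hyperbolic and commutes with $\fs$, and $Z\in\z$ is nilpotent and commutes with $D+Y$.

The vectors $e^{-2t}\pi(e^{t(D+Y)})f$ and $\pi(e^{-tZ})f$ have the same class in $V/UV$. The Sobolev norms of the latter grow polynomially in $t$. By the Borel--Cantelli lemma, the same holds for $t\in\ZZ$ in almost every constituent under $S\times\exp(\RR Y)$. In such a constituent $e^{tY}$ acts by a unitary scalar. So an obstruction with exponent $\beta$ grows like $e^{(\re\beta-2)t}$, and letting $t\to\pm\infty$ shows that it vanishes unless $\beta=2$. By Lemma \ref{basic}(2), $Dv=2v$.

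Hence $(Y+Z)v=0$, and comparing weights gives $(Y+Z_0)v=0$. The relation $[D+Y,Z]=0$ means that $[Y,Z_i]=-iZ_i$ for all $i$. In particular $Y+Z_0$ is a Jordan decomposition, so Lemma \ref{basic}(4) forces $Y=Z_0=0$. Then $Z=0$ as well. Thus $X=D$, and $\fu$ is graded.

By Lemma \ref{restrict} and the unipotent case, $\fu$ lies in a simple ideal. This ideal contains $\fs$, and we restrict $\pi$ to its group. The vector $U^{-1}f\in Q^U$ has weight $0$, so it is killed by $\fs$ as well as by $\fu$. Proposition \ref{classify}, applied to the homogeneous elements of $\fu$, places $\h$ in a block.
\end{proof}

\section{Proof of Theorem \ref{B}}

\subsection{Strategy}
Let $\fl$ be one of the subalgebras (E1)--(E4). By Lemma \ref{restrict}, a nontrivial cocycle on $\fl$ remains nontrivial on every nonzero triangular subalgebra of $\fl$. So it suffices to find $\Gamma$ with $H^1(\fl,L^2_0(G/\Gamma)^\infty)\ne0$. We construct cocycles in representations that are known to occur in such spaces.

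\subsection{Homogeneous functions}
Let $G=\SL(n,\RR)$ act on $\mathcal C=\RR^n\setminus\{0\}$, and put $\kappa=n/2$. Alternatively, let $G=\SO(p,q)^\circ$ with $q\ge2$ act on the set $\mathcal C$ of nonzero null vectors, and put $\kappa=(p+q-2)/2$. For $s\in-\kappa+i\RR$, the smooth functions on $\mathcal C$ that are positively homogeneous of degree $s$ are the smooth vectors of a unitary representation $I_s$. Its even and odd parts are induced from unitary characters of the stabilizer of a rational line.

Let $\Gamma\subset G$ be the principal congruence subgroup of level $3$. An element of $\Gamma$ that preserves the line fixes it pointwise. So the theory of Eisenstein series \cite{La} embeds $\int_1^2I_{-\kappa+it}\,dt$ in $L^2_0(G/\Gamma)$. It therefore suffices to find nontrivial cocycles in $I_s^\infty$ that depend continuously on $s$.

For (E1) we follow Wang \cite{W1}. The algebra acts by the fields $x_1\partial_j$, $j\ge2$. Put $\varphi=|x|^{s+1}$ and $\omega(x_1\partial_j)=\partial_j\varphi$. This is a cocycle. If it were the coboundary of $P'\in I_s^\infty$, then $\varphi-x_1P'$ would not depend on $x_2,\dots,x_n$. This function tends to $0$ at infinity, as $\re s+1<0$. So $\varphi=x_1P'$, which fails where $x_1=0$.

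For (E2) and (E3) we use a smooth form of the familiar half-space cocycle of real hyperbolic space. Let $\fl=\so(m,1)$ act on the coordinates $x_0,\dots,x_m$, preserving $\sigma=x_1^2+\dots+x_m^2-x_0^2$. In case (E3), the remaining coordinates $y$ satisfy $|y|^2=\sigma$ on $\mathcal C$. Let $\psi$ be a smooth function equal to the sign function outside $[-1,1]$. On $\{\sigma>0\}$ put
\[
P=\sigma^{s/2}\,\psi(x_0/\sqrt\sigma).
\]
For $X\in\fl$, the function $XP$ is supported where $x_0^2\le\sigma$. This is a closed cone in $\mathcal C$ contained in $\{\sigma>0\}$. So $XP$ extends by zero to an element of $I_s^\infty$, and $X\mapsto XP$ is a cocycle.

If it were the coboundary of $P'\in I_s^\infty$, then $P-P'$ would be constant on each connected hyperboloid given by $\sigma=1$ and a fixed $y$. But $P'$ tends to $0$ at infinity, while $P$ tends to $1$ at one end of the hyperboloid and to $-1$ at the other.

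\subsection{The remaining groups}
For $\g=\so(p,1)$, Millson \cite{Mi} constructed cocompact lattices with positive first Betti number. For these, $H^1(\g,C^\infty(G/\Gamma))$ is the first de Rham cohomology of $G/\Gamma$, which is nonzero. The constants contribute nothing, because $H^1(\g,\CC)=0$.

For (E4) we use \cite[Chapter VIII, \S\S2 and 5]{BW}. The oscillator representation of $\SU(p,q)$ on $L^2(\RR^{p+q})$ is a sum of irreducible representations, each spanned by Hermite functions. Each of them occurs in $L^2_0(G/\Gamma)$ for some cocompact arithmetic lattice $\Gamma$. For $q=1$, one of them has nonzero first cohomology.

Take a nontrivial cocycle of $\su(p,1)$ whose values are finite sums of Hermite functions in that constituent of $L^2(\RR^{p+1})$. Multiply it by a Hermite function of the other $q-1$ variables. The result is a cocycle of $\su(p,1)$ in the smooth vectors of one constituent for $\SU(p,q)$. It is nontrivial, because pairing with that Hermite function recovers the original cocycle. This completes the proof of Theorem \ref{B}. \qed

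\subsection{Remarks on the simple case}
Theorem A$'$ combines Theorems \ref{A} and \ref{B}.

For Theorem B$'$, recall that the simple groups without property (T) are those with Lie algebra $\so(m,1)$ or $\su(m,1)$. For them rigidity fails by Theorem \ref{B}, or by \cite{FF} in the case of $\Sl(2,\RR)$. The other algebras of real rank one have $\dim\n_0\ge2$ and do not appear in (E1)--(E4). In higher rank, the unipotent subalgebras of (E1)--(E4) have dimension at most $n-1$, $n-2$, $p-1$ and $2p-1$, respectively. Each of these numbers is less than $\dim\n_0$. So $\n_0$ is not exceptional, and Theorem \ref{A} applies.

\end{document}
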